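\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}
\newtheorem{Ex}[Th]{Example}
\def\R{\mathbb R}
\def\N{\mathbb N}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}

\title[Subpolynomial growth of Sobolev and Gevrey norms]{Subpolynomial growth of Sobolev and Gevrey norms for Schr\"odinger and KdV-type equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35Q53, 35B40, 35B65}
\keywords{Growth of Sobolev norms, radius of analyticity, nonlinear Schr\"odinger equation, generalized KdV equation}

\begin{document}

\begin{abstract}
We study the long time behavior of higher norms for nonlinear Schr\"odinger equations on $\R^n$ and generalized Korteweg--de Vries equations on $\R$. The nonlinearity is a polynomial with coefficients of either sign, vanishing to order at least four when $n=1$. We prove that if a solution stays bounded in one subcritical Sobolev space (of order above $1/2$ when $n=1$), then all its higher Sobolev norms grow at most like $\exp(C\sqrt{\log t})$, and its radius of analyticity decays at most like $\exp(-C\sqrt{\log t})$. Neither smallness nor scattering is assumed. The result applies to every smooth solution of the quartic KdV equation and of the cubic-quintic Schr\"odinger equation in the plane, where the previous bounds were powers of $t$.
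\end{abstract}

\maketitle

\section{Introduction}

This paper deals with two Cauchy problems on $[0,T]\times\R^n$. The first is the nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta u=\sum_{k=1}^m c_k|u|^{2k}u\\
u(0,x)=g(x),
\end{cases}
\end{equation}
where $c_1=0$ if $n=1$. The second, for $n=1$ and real valued $u$, is the generalized Korteweg--de Vries equation
\begin{equation}\label{KdV}
\begin{cases}
\partial_tu+\partial_x^3u=\partial_x\sum_{p=4}^m c_pu^p\\
u(0,x)=g(x).
\end{cases}
\end{equation}
The coefficients are real constants of arbitrary sign. Mass and energy often keep the $H^1$-norm of $u$ bounded, but they give no control of the $H^s$-norms with $s>1$. The growth of these norms measures how fast energy can move to high frequencies.

Iterating the local theory gives exponential bounds. Polynomial bounds go back to Bourgain \cite{B1} and to Staffilani \cite{St}, who treated both Schr\"odinger and KdV equations. For solutions of the cubic equation on $\R^2$ which are bounded in $H^1$, Colliander, Delort, Kenig and Staffilani \cite{CDKS} obtained the rate $t^{\frac23(s-1)+}$. Further polynomial bounds are in \cite{PTV,So1,So2}. With the periodic problem in mind, Bourgain \cite{B2} asked whether the growth is in fact slower than every power of $t$.

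On $\R^n$ the answer is positive for solutions with global space-time bounds, which scatter and whose higher norms stay bounded. This covers many defocusing equations, see for instance \cite{Do} and the recent paper \cite{SZ}. When the equation has solitary waves such bounds are false, and the asymptotic behavior of large solutions is in general unknown; see \cite{Tao} for a partial description when $n\geq5$. To our knowledge, only polynomial estimates were available for general solutions in this situation, even for the quartic KdV equation.

The analytic theory is in a similar state. For data which extend holomorphically to a strip, Bona, Gruji\'c and Kalisch \cite{BGK} bounded the width of the strip at time $t$ from below by a negative power of $t$. Later papers, for instance \cite{ST,Te}, improved the power or treated other equations.

Here we show that, in both problems, no power of $t$ is needed. Let $\|\cdot\|$ denote the norm of $L^2(\R^n)$, and set
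$$\sigma_*=\frac n2-\frac1m\quad\text{if }n\geq2,\qquad\qquad \sigma_*=\frac12\quad\text{if }n=1 .$$
For $n\geq2$ this is the scaling exponent of the highest power in \eqref{NLS}.

\begin{Th}\label{main}
Let $\sigma>\sigma_*$ and $E>0$. There is $c>0$, depending only on the equation, $\sigma$ and $E$, such that the function
$$\omega(t)=\exp\big(c\sqrt{\log(2+t)}\,\big)$$
has the following property. Let $u\in C([0,T];H^\infty(\R^n))$ solve \eqref{NLS} or \eqref{KdV} and satisfy
\begin{equation}\label{hyp}
\sup_{0\le t\le T}\|u(t)\|_{H^\sigma}\le E .
\end{equation}
\begin{itemize}
\item[(i)] For every $s>\sigma$,
\begin{equation}\label{sob}
\|u(t)\|_{H^s}\le C_s\big(\|g\|_{H^s}+\omega(t)^{s-\sigma}\big),\qquad t\in[0,T].
\end{equation}
\item[(ii)] If $\theta\geq1$ and $\|\partial^\alpha g\|\le A^{|\alpha|+1}\alpha!^\theta$ for all $\alpha\in\N^n$, then
\begin{equation}\label{gev}
\|\partial_x^\alpha u(t)\|\le C_{A,\theta}^{|\alpha|+1}\,\omega(t)^{|\alpha|}\,\alpha!^\theta,\qquad \alpha\in\N^n,\ t\in[0,T].
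\end{equation}
\end{itemize}
Apart from their subscripts, the constants depend only on the equation, $\sigma$ and $E$.
\end{Th}

One can take $\sigma=1$ whenever the equation is energy subcritical. In the following cases \eqref{hyp} is then automatic.

\begin{Cor}\label{cor}
Consider either the quartic KdV equation $\partial_tu+\partial_x^3u=\pm\partial_x(u^4)$, or \eqref{NLS} with $n\le2$ and $c_m>0$, for instance
$$i\partial_tu+\Delta u=-|u|^2u+|u|^4u\qquad\text{on }\R^2 .$$
For every $g\in H^\infty$ the solution is global, and $\|u(t)\|_{H^s}=O(t^\varepsilon)$ as $t\to+\infty$ for all $s$ and all $\varepsilon>0$. If $g$ satisfies the assumption of {\rm(ii)} with $\theta=1$, then $u(t)$ extends holomorphically to the strip $|\Im x|<c'/\omega(t)$, with $c'>0$ independent of $t$.
\end{Cor}

\begin{Rem}
The proof starts from the weight used by Ascanelli and Cappiello \cite{AC} for linear Schr\"odinger-type equations, which builds on work of Doi \cite{Doi} and of Kajitani and Baba \cite{KB}. In \cite{AC} the harmful coefficient is dominated by a fixed positive function, and the weight is a primitive of that function along the free rays. Our harmful coefficient is a power of the solution. Its position is unknown, so no fixed decaying majorant is available. We integrate the mass density of the solution instead, and the conservation law gives the time derivative of the weight.
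\end{Rem}

\begin{Rem}
The resulting identity is of bilinear virial type, cf.\ Planchon and Vega \cite{PV}. Dodson \cite{Do} and Ifrim and Tataru \cite{IT} used identities of this type to prove bilinear estimates on long time intervals, for almost periodic and for small solutions respectively. Our induction on the frequency is modelled on Dodson's long time Strichartz estimates. Almost conservation laws which are uniform in the length of the interval appear in \cite{SZ}, for the defocusing cubic equation on $\R^3$. In the present argument nothing is assumed on the low frequencies of $u$ beyond \eqref{hyp}. Raising the frequency threshold $K$ by a fixed factor multiplies the length of the controlled time interval by a power of $K$, and this produces the rate $\omega$.
\end{Rem}

Section \ref{sec2} introduces the function spaces and states the multilinear estimates, whose proofs are collected in the Appendix. Section \ref{sec3} constructs the weight and derives the main estimate. Theorem \ref{main} is proved in Section \ref{sec4}. Section \ref{sec5} gives further applications and describes what remains open.

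\section{Function spaces and multilinear estimates}\label{sec2}

We treat the two equations together, setting
$$S(t)=e^{it\Delta},\ \ \nu=\tfrac12\quad\text{for \eqref{NLS}},\qquad\qquad S(t)=e^{-t\partial_x^3},\ \ \nu=1\quad\text{for \eqref{KdV}}.$$
Constants in the symbol $\lesssim$ depend only on the equation, $\sigma$ and $E$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$.

\subsection{Function spaces}
The letters $K,L,M,N$ denote numbers in $\{1,2,4,\dots\}$. Fix a radial $\chi\in C_c^\infty(\R^n)$ with $0\le\chi\le1$, $\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\geq2$. Put
$$P_{\le N}=\chi(D/N),\quad P_{>N}=1-P_{\le N},\quad P_1=P_{\le1},\quad P_N=P_{\le N}-P_{\le N/2}\ \ (N\geq2),$$
and write $u_N=P_Nu$. There is a constant $C_*$, depending only on $\chi$, such that the kernel of $\partial_{x_j}P_{\le2N}$ has $L^1$-norm at most $C_*N$. Let $d$ be the degree of the nonlinearity. We fix a power of two
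$$R\geq\max\{32\sqrt n,\ 16d,\ 4C_*\}.$$

Let $I$ be a compact interval with left endpoint $t_0$. The norms $L^q$ and $L^qL^r$ are space-time norms with $t\in I$. We use the space of functions of bounded quadratic variation from \cite{KT,HHK}.

\begin{Def}
$X=X(I)$ is the space of right continuous $z:I\to L^2(\R^n)$ such that
$$\|z\|_X=\|z(t_0)\|+\sup\Big(\sum_j\|S(-t_j)z(t_j)-S(-t_{j-1})z(t_{j-1})\|^2\Big)^{1/2}<\infty,$$
where the supremum runs over the finite partitions of $I$. We denote by $X_N$ the subspace of functions with spectrum in $\{N/2\le|\xi|\le2N\}$.
\end{Def}

We have $\|z\|_{L^\infty L^2}\le\|z\|_X$ and $\|S(t)\varphi\|_X=\|\varphi\|$. A bounded Fourier multiplier acts on $X$ with its $L^2$ operator norm. The norm increases with $I$, and it is subadditive when adjacent intervals are joined.

We call the pair $(K,I)$ \emph{admissible} if
\begin{equation}\label{adm}
K\geq K_0,\qquad |I|\le\exp\big((\log K)^2\big).
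\end{equation}
Here $K_0\geq4$ is a large dyadic number depending only on the equation, $\sigma$ and $E$. It will be enlarged finitely many times, and the implicit constants do not depend on it.

\begin{Def}
For $(K,I)$ admissible and $a\in C^1(I;H^\infty)$ we set
\begin{align*}
\|a\|_{Y}=\|a\|_{Y(K,I)}&=\sup_{M>K}M^\sigma\|P_Ma\|_X,\\
[a]&=\sup N^{\nu-\frac18}M^{-\frac{n-1}2}\|(P_{\le M}a)\,z\|_{L^2},\\
\|a\|_Z=\|a\|_{Z(K,I)}&=\sup_{M\geq1}M^\sigma\|P_Ma\|_{L^\infty L^2}+\|a\|_Y+[a].
\end{align*}
The supremum defining $[a]$ runs over $N\geq RK$, $M\le N/R$ and $z\in X_N$ with $\|z\|_X\le1$.
\end{Def}

These quantities are invariant under translations in $x$. Hence
\begin{equation}\label{conv}
\|\kappa*a\|_Z\le\|\kappa\|_{L^1(\R^n)}\|a\|_Z .
\end{equation}
Since $S(-t)a(t)$ is Lipschitz with values in $H^\sigma$, the function $t\mapsto\|a\|_{Y(K,[t_0,t])}$ is continuous. Its value at $t_0$ is at most $2^\sigma\|a(t_0)\|_{H^\sigma}$.

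\subsection{Multilinear estimates}
Put $\ell_N=(\log N)^4$. For functions $a,z$ on $I\times\R^n$ define
$$(a\otimes z)(t,r,y',x')=\overline{a(t,r,y')}\,z(t,r,x'),\qquad r\in\R,\quad x',y'\in\R^{n-1}.$$
If $a$ has spectrum in $\{|\xi|\le2M\}$, Bernstein's inequality in $y'$ gives
\begin{equation}\label{bern}
\|az\|_{L^2}\lesssim M^{\frac{n-1}2}\|a\otimes z\|_{L^2}.
\end{equation}
The next lemma transfers classical estimates for free solutions to the space $X$.

\begin{Lemma}\label{lin}
Let $(K,I)$ be admissible, $N\geq K$ and $z\in X_N$.
\begin{itemize}
\item[(a)] If $n=1$, then $\|z\|_{L^6}\lesssim\|z\|_X$. If $n\geq2$, then $\|z\|_{L^2L^{2n/(n-2)}}\lesssim\ell_N\|z\|_X$.
\item[(b)] If $a\in X$ has spectrum in $\{|\xi|\le2M\}$ and $M\le4N/R$, then
$$\|az\|_{L^2}\lesssim\ell_NM^{\frac{n-1}2}N^{-\nu}\|a\|_X\|z\|_X .$$
\item[(c)] In the Schr\"odinger case, if $a\in X_M$ and $M\geq\max\{K,N/R\}$, then
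$$\big\||D_r|^{1/2}(a\otimes z)\big\|_{L^2}\lesssim\ell_M\|a\|_X\|z\|_X .$$
\item[(d)] In the KdV case, let $a\in X_M$ with $M\geq\max\{K,N/R\}$. If $a$ has negative spectrum and $z$ has positive spectrum, then
$$\big\||D|^{1/2}(az)\big\|_{L^2}\lesssim\ell_MM^{-1/2}\|a\|_X\|z\|_X .$$
\item[(e)] In the KdV case, if $z_j\in X_{N_j}$ and $N_j\geq K$ for $1\le j\le5$, then
$$\Big|\int_I\!\int z_1\cdots z_5\,dx\,dt\Big|\lesssim\prod_j\|z_j\|_X .$$
\end{itemize}
\end{Lemma}

Let $K'\geq K$. Writing $P_{>K'}a=\sum_{M>K'}P_Ma$, and using (b) and $\sigma>0$, we get
\begin{equation}\label{high}
\|P_{>K'}a\|_{Z(K,I)}\lesssim\|a\|_{Y(K',I)}.
\end{equation}

Let $p$ be one of the degrees allowed in the nonlinearity. Let $\mathcal M(a_1,\dots,a_p)$ stand for $a_1\bar a_2a_3\cdots\bar a_{p-1}a_p$ in the Schr\"odinger case and for $\partial_x(a_1\cdots a_p)$ in the KdV case. Set
$$\mathcal D(a_1,\dots,a_p)(t)=\int_{t_0}^tS(t-t')\mathcal M(a_1,\dots,a_p)(t')\,dt' .$$
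By Duhamel's formula, $u-S(t-t_0)u(t_0)$ is a fixed linear combination of the terms $\mathcal D(u,\dots,u)$.

\begin{Prop}\label{multi}
There is $\gamma\in(0,1)$ such that, for $(K,I)$ admissible, $N\geq R^2K$ and $a_j\in C^1(I;H^\infty)$,
\begin{equation}\label{tame}
\|P_N\mathcal D(a_1,\dots,a_p)\|_X\lesssim N^{-\gamma}\sum_{j=1}^p\Big(\prod_{i\neq j}\|a_i\|_Z\Big)\sum_{M>N/R}\|P_Ma_j\|_X .
\end{equation}
In particular,
\begin{equation}\label{alg}
\|\mathcal D(a_1,\dots,a_p)\|_{Y(R^2K,I)}\lesssim K^{-\gamma}\prod_{j=1}^p\|a_j\|_{Z(K,I)} .
\end{equation}
\end{Prop}

\section{The weight function}\label{sec3}

To use Proposition \ref{multi} we must estimate $[u]$, that is, the interaction between the low frequencies of $u$ and a fast free wave. Lemma \ref{lin} does not suffice, because the $X$-norm of the low frequencies can grow like a power of $|I|$. This already happens for a solitary wave.

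In \cite[Section 3]{AC} a term dominated by a positive function $G$ is controlled through a weight solving $\xi\cdot\nabla_x\lambda=|\xi|G$. In one region of phase space that weight depends on $x$ only through the component of $x$ along $\xi$. We use a weight of the same form. For waves moving in the direction of increasing $x_1$ we take $\lambda(t,x_1)$, where
\begin{equation}\label{lambda}
\lambda(t,r)=\int_{-\infty}^r\int_{\R^{n-1}}|u(t,y_1,y')|^2\,dy'\,dy_1 .
\end{equation}
We have $0\le\lambda\le E^2$. Since the weight is bounded, there is no need to exponentiate it. It leads to the following estimate, whose right-hand side involves only the frequencies of $u$ above $K$.

\begin{Prop}\label{key}
Let $u$ be as in Theorem \ref{main} and let $(K,I)$ be admissible, with $I\subset[0,T]$. Then
$$\|u\|_Z\lesssim(1+\|u\|_Y)^2 .$$
\end{Prop}

In the rest of this section we fix $N\geq RK$ and write
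$$v=P_{\le N/R}u,\qquad h=u-v=\sum_{M>N/R}u_M,\qquad w=S(t)\varphi,\qquad \|\varphi\|=1 .$$
Every term of $h$ satisfies $\|u_M\|_X\le M^{-\sigma}\|u\|_Y$.

\begin{Lemma}\label{lemS}
In the Schr\"odinger case, if $\varphi$ has spectrum in $\{N/2\le|\xi|\le2N,\ \xi_1\geq N/(2\sqrt n)\}$, then
$$\|v\otimes w\|_{L^2}\lesssim N^{-1/2}(1+\|u\|_Y).$$
\end{Lemma}

\begin{proof}
Since the $c_k$ are real, $\partial_t|u|^2=-2\operatorname{div}\Im(\bar u\nabla u)$. The same law holds for $w$. In particular $\partial_t\lambda=-2\int\Im(\bar u\,\partial_ru)\,dy'$. Put $\Gamma=u\otimes w$. With $u$ evaluated at $(t,r,y')$ and $w$ at $(t,r,x')$, we find
\begin{align*}
\frac d{dt}\int\lambda(t,x_1)|w|^2dx&=2\int\Big(|u|^2\Im(\bar w\,\partial_rw)-\Im(\bar u\,\partial_ru)|w|^2\Big)dr\,dy'dx'\\
&=2\int\Im(\bar\Gamma\,\partial_r\Gamma)\,dr\,dy'dx'=2(D_r\Gamma,\Gamma).
\end{align*}
Here $D_r=-i\partial_r$, and the scalar product is that of $L^2(\R^{2n-1})$. Hence $2\int_I(D_r\Gamma,\Gamma)\,dt\le E^2$.

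Split $\Gamma=\Gamma_1+\Gamma_2$, with $\Gamma_1=v\otimes w$ and $\Gamma_2=h\otimes w$. The frequencies of $\Gamma_1$ in the variable $r$ are at least
$$\frac N{2\sqrt n}-\frac{2N}R\geq\frac N{4\sqrt n}.$$
In particular $D_r\Gamma_1=|D_r|\Gamma_1$, and the Cauchy--Schwarz inequality gives
$$\int_I(D_r\Gamma,\Gamma)\,dt\geq\frac12\big\||D_r|^{1/2}\Gamma_1\big\|_{L^2}^2-3\big\||D_r|^{1/2}\Gamma_2\big\|_{L^2}^2 .$$
The first term on the right is at least $N\|\Gamma_1\|_{L^2}^2/(8\sqrt n)$. By Lemma \ref{lin}(c),
$$\big\||D_r|^{1/2}\Gamma_2\big\|_{L^2}\lesssim\sum_{M>N/R}\ell_MM^{-\sigma}\|u\|_Y\lesssim\|u\|_Y .$$
Thus $N\|\Gamma_1\|_{L^2}^2\lesssim1+\|u\|_Y^2$.
\end{proof}

For the KdV equation the mass flux contains a nonlinear term, and waves of opposite frequencies travel together. The argument therefore needs a few more steps.

\begin{Lemma}\label{lemK}
In the KdV case, if $\varphi$ has spectrum in an interval $J\subset[N/2,2N]$ of length $N/R$, then
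$$\|vw\|_{L^2}\lesssim N^{-1}(1+\|u\|_Y)^2 .$$
\end{Lemma}

\begin{proof}
Let $\beta$ be the supremum of $\|vw\|_{L^2}$ over all normalized $\varphi$ with spectrum in $J$. It is finite, since $v$ is bounded and $I$ is compact.

\smallskip
\noindent\textbf{Step 1.} With $G(u)=\sum_p\frac{2p}{p+1}c_pu^{p+1}$ we have
$$\partial_t\lambda=-(u^2)_{xx}+3u_x^2+G(u),\qquad\partial_t|w|^2=\partial_x\big(-(|w|^2)_{xx}+3|w_x|^2\big).$$
After integration by parts the terms with second derivatives cancel, and
$$\frac d{dt}\int\lambda|w|^2dx=-3\int\big(u^2|w_x|^2-u_x^2|w|^2\big)dx+\int G(u)|w|^2dx .$$
Since $\sigma>1/2$, we have $|u|+|v|\lesssim1$. Hence $|G(u)|\lesssim u^4\lesssim v^2+h^4$. By Lemma \ref{lin}(a), $\|h\|_{L^6}\lesssim\|u\|_Y$ and $\|w\|_{L^6}\lesssim1$. Introduce the symmetric bilinear form
$$Q(a,b)=\int_I\!\int\big(ab\,|w_x|^2-a_xb_x|w|^2\big)\,dx\,dt .$$
Integrating the identity over $I$, we obtain
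\begin{equation}\label{Q}
Q(v,v)+2Q(v,h)+Q(h,h)\le C\big(1+\beta^2+\|u\|_Y^4\big).
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We estimate the three terms on the left. The set of competitors $\varphi$ is invariant under translations, and $v_x=\partial_xP_{\le2N/R}v$. So Minkowski's inequality gives $\|v_xw\|_{L^2}\le C_*N\beta/R\le N\beta/4$. Thus
$$Q(v,v)\geq\|vw_x\|_{L^2}^2-N^2\beta^2/16 .$$

The spectra of $|w|^2$ and $|w_x|^2$ lie in $[-N/R,N/R]$. Therefore $Q(v,h)=Q(v,\tilde h)$, where $\tilde h=u_{2N/R}+u_{4N/R}$. By Lemma \ref{lin}(b),
$$\|\tilde hw_x\|_{L^2}+\|\tilde h_xw\|_{L^2}\lesssim\ell_NN^{-\sigma}\|u\|_Y\lesssim\|u\|_Y .$$
As $\|vw_x\|_{L^2}\le2N\beta$, this gives $|Q(v,h)|\lesssim N\beta\|u\|_Y$.

Finally, write $h=f+\bar f$, where $f$ is the part of $h$ with negative spectrum. The spectra of $f^2$ and $f_x^2$ lie in $(-\infty,-2N/R]$, so $Q(f,f)=Q(\bar f,\bar f)=0$. Hence
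$$Q(h,h)=2Q(f,\bar f)=2\Re\int_I\!\int(fw_x-f_xw)\,\overline{\partial_x(fw)}\,dx\,dt .$$
Applying Lemma \ref{lin}(d) to each dyadic piece of $f$, and using $\sigma>1/2$, we find
\begin{align*}
|Q(h,h)|&\le2\big\||D|^{1/2}(fw_x-f_xw)\big\|_{L^2}\big\||D|^{1/2}(fw)\big\|_{L^2}\\
&\lesssim\Big(\sum_{M>N/R}\ell_MM^{\frac12-\sigma}\Big)^2\|u\|_Y^2\lesssim\|u\|_Y^2 .
\end{align*}

\smallskip
\noindent\textbf{Step 3.} On functions with spectrum in $J$, the operator $\partial_x$ has an inverse of norm at most $2/N$. So the supremum of $\|vw_x\|_{L^2}$ over $\varphi$ is at least $N\beta/2$. Inserting Step 2 in \eqref{Q} and taking this supremum, we get
$$N^2\beta^2\lesssim1+\beta^2+N\beta\|u\|_Y+\|u\|_Y^4 .$$
For $K_0$ large the term $\beta^2$ on the right is absorbed, and the assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By \eqref{hyp}, only $[u]$ has to be estimated. Let $M\le N/R$. Then $P_{\le M}u$ equals either $v$ or $P_{\le M}v$. The assumptions on $\varphi$ in Lemmas \ref{lemS} and \ref{lemK} are translation invariant. So the conclusions hold for all translates of $v$, and by Minkowski's inequality for $P_{\le M}u$.

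Let now $\varphi$ have spectrum in $\{N/2\le|\xi|\le2N\}$. In the Schr\"odinger case, split it into $2n$ orthogonal pieces, each with spectrum in a set $\{\pm\xi_j\geq N/(2\sqrt n)\}$. After permuting and reflecting the coordinates, Lemma \ref{lemS} and \eqref{bern} apply to each piece. In the KdV case, split the spectrum into $3R$ intervals of length $N/R$. Lemma \ref{lemK} applies to the positive ones, and to the negative ones after complex conjugation. In both cases
$$\|(P_{\le M}u)\,S(t)\varphi\|_{L^2}\lesssim M^{\frac{n-1}2}N^{-\nu}(1+\|u\|_Y)^2\|\varphi\| .$$
Since $\|P_{\le M}u\|_{L^\infty}\lesssim N^{n/2}$, Lemma \ref{transfer}(ii) and \eqref{adm} extend this estimate to $z\in X_N$. The extension costs a factor $(\log N)^2\lesssim N^{1/8}$, which is allowed in the definition of $[u]$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec4}

Put $B=2^\sigma E+1$ and $\delta=\gamma/(4d)$. All intervals below are contained in $[0,T]$. We first show that a weak bound above the frequency $K$ yields a strong bound above $R^2K$.

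\begin{Lemma}\label{improve}
If $(K,I)$ is admissible and $\|u\|_{Y(K,I)}\le K^\delta$, then $\|u\|_{Y(R^2K,I)}\le B$.
\end{Lemma}

\begin{proof}
Proposition \ref{key} gives $\|u\|_{Z(K,I)}\lesssim K^{2\delta}$. By Duhamel's formula, \eqref{hyp} and \eqref{alg},
$$\|u\|_{Y(R^2K,I)}\le2^\sigma E+CK^{2d\delta-\gamma}=2^\sigma E+CK^{-\gamma/2}.$$
This is at most $B$ if $K_0$ is large.
\end{proof}

We now fix $K_0$, requiring in addition that $K_0^{\delta/2}\geq2B$.

\begin{Lemma}\label{long}
There is $K\le\omega(T)$ such that $(K,[0,T])$ is admissible and $\|u\|_{Y(K,[0,T])}\le B$.
\end{Lemma}

\begin{proof}
\textbf{Step 1.} We find $\tau_0\in(0,1]$, independent of $u$ and $T$, such that $\|u\|_{Y(K_0,I)}\le B$ whenever $|I|\le\tau_0$. By continuity in the right endpoint of $I$, it suffices to prove this under the assumption $\|u\|_{Y(K_0,I)}\le K_0^\delta$.

Lemma \ref{improve} takes care of the frequencies $N>R^2K_0$. For $N\le R^2K_0$ we bound the quadratic variation by the total variation and use Bernstein's inequality from $L^1$ to $L^2$. This gives
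$$N^\sigma\|u_N\|_X\le2^\sigma E+C(K_0)\sum_p\|u\|_{L^p}^p ,$$
where $p$ runs over the degrees in the nonlinearity. If $n\neq2$, Sobolev embedding gives $\|u\|_{L^p}^p\lesssim|I|$; for $n\geq3$ we use here that $p\le2m+1\le nm$. If $n=2$, Sobolev embedding and Lemma \ref{lin}(a) give
$$\|u\|_{L^p}^p\le|I|^{1/2}\|u\|_{L^\infty L^{p-1}}^{p-1}\|u\|_{L^2L^\infty}\le C(K_0)|I|^{1/2}.$$
So a small $\tau_0$ has the required property.

\smallskip
\noindent\textbf{Step 2.} Define $K_j=R^{2j}K_0$ and $\tau_{j+1}=K_j^{\delta/2}\tau_j$. Since $\log K_j\geq j+1$, we have
\begin{equation}\label{tau}
\log\tau_{j+1}\le(j+1)\log K_j\le(\log K_j)^2,\qquad\log\tau_j\geq\log\tau_0+\delta j^2/4 .
\end{equation}
We claim that $\|u\|_{Y(K_j,I)}\le B$ whenever $|I|\le\tau_j$. The case $j=0$ is Step 1. Assume the claim for $j$, and let $|I|\le\tau_{j+1}$. Divide $I$ into at most $2K_j^{\delta/2}$ intervals of length at most $\tau_j$. By subadditivity,
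$$\|u\|_{Y(K_j,I)}\le2BK_j^{\delta/2}\le K_j^\delta .$$
The pair $(K_j,I)$ is admissible by \eqref{tau}. So Lemma \ref{improve} gives the claim for $j+1$.

Take $K=K_j$, where $j$ is the first index with $\tau_j\geq T$. By \eqref{tau}, the pair $(K,[0,T])$ is admissible and $j\le C\sqrt{\log(2+T)}$. Hence $K\le\omega(T)$ for a suitable $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It is enough to prove the estimates at $t=T$. Take $K$ from Lemma \ref{long} and replace it by $\max\{K,K_*\}$. The large dyadic number $K_*$ may depend on $s$ in part (i), and on $A,\theta$ in part (ii). Put $K'=R^2K$, so that $K'\le R^2K_*\omega(T)$. Enlarging $K$ preserves admissibility and the bound $\|u\|_Y\le B$. So Proposition \ref{key} gives
\begin{equation}\label{Z1}
\|u\|_{Z(K,[0,t])}\lesssim1,\qquad t\in[0,T].
\end{equation}

(i) Let $b_N=\|u_N\|_{X([0,T])}$. By \eqref{tame} and \eqref{Z1},
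$$b_N\le\|P_Ng\|+CK^{-\gamma}\sum_{M>N/R}b_M,\qquad N>K' .$$
The quantity $\Sigma=(\sum_{N>K'}N^{2s}b_N^2)^{1/2}$ is finite because $u$ is smooth. Moreover $b_M\le BM^{-\sigma}$ for $K<M\le K'$. Since $s>0$, Young's inequality for sequences yields
$$\Sigma\le C_s\|g\|_{H^s}+C_sK^{-\gamma}\big(\Sigma+(K')^{s-\sigma}\big).$$
For $K_*$ large we absorb $\Sigma$ into the left-hand side. Then \eqref{sob} follows from
$$\|u(T)\|_{H^s}\le C_s\big(E\,(K')^{s-\sigma}+\Sigma\big).$$

(ii) Put $\mu_\alpha=(K')^{-|\alpha|}\alpha!^{-\theta}$. For $q\in\N$ and $t\in[0,T]$ define
$$\mathcal Y_q(t)=\sum_{|\alpha|\le q}\mu_\alpha\|\partial^\alpha u\|_{Y(K',[0,t])},\qquad\mathcal Z_q(t)=\sum_{|\alpha|\le q}\mu_\alpha\|\partial^\alpha u\|_{Z(K,[0,t])}.$$
By Bernstein's inequality, the kernel of $\partial^\alpha P_{\le K'}$ has $L^1$-norm at most $C(2K')^{|\alpha|}$. Since $\sum_\alpha2^{|\alpha|}\alpha!^{-\theta}\le e^{2n}$, we deduce from \eqref{conv}, \eqref{high} and \eqref{Z1} that
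\begin{equation}\label{ZY}
\mathcal Z_q(t)\lesssim1+\mathcal Y_q(t).
\end{equation}

The assumption on $g$ implies $\|\partial^\alpha g\|_{H^\sigma}\le A_1^{|\alpha|+1}\alpha!^\theta$, with $A_1$ depending on $A,\theta,\sigma,n$. If $K_*\geq2A_1$, then
$$2^\sigma\sum_\alpha\mu_\alpha\|\partial^\alpha g\|_{H^\sigma}\le2^{\sigma+n}A_1=:A_2 .$$
Moreover, since $\theta\geq1$,
$$\mu_\alpha\,\frac{\alpha!}{\alpha_1!\cdots\alpha_p!}\le\mu_{\alpha_1}\cdots\mu_{\alpha_p}\qquad\text{if }\alpha_1+\dots+\alpha_p=\alpha .$$
We differentiate Duhamel's formula and apply the Leibniz rule, \eqref{alg} and \eqref{ZY}. This gives
$$\mathcal Y_q(t)\le A_2+CK^{-\gamma}\big(1+\mathcal Y_q(t)\big)^d,$$
with $C$ independent of $q$ and $t$. The function $\mathcal Y_q$ is continuous and $\mathcal Y_q(0)\le A_2$. If $CK_*^{-\gamma}(A_2+2)^d<1$, it can never take the value $A_2+1$. So $\mathcal Y_q(T)$ and $\mathcal Z_q(T)$ are bounded uniformly in $q$. As $\|\partial^\alpha u(T)\|\lesssim\|\partial^\alpha u\|_Z$, we obtain \eqref{gev}.
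\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Conservation of mass and energy gives \eqref{hyp} with $\sigma=1$ on the whole lifespan. For the quartic KdV equation this follows from the inequality $\int|u|^5dx\lesssim\|u\|^{7/2}\|u_x\|^{3/2}$. For \eqref{NLS} with $c_m>0$ it follows because the potential energy density is at least $-C|u|^2$. By the classical local theory, a smooth solution can be continued as long as one norm $H^s$ with $s>n/2+1$ stays bounded. So $u$ is global by \eqref{sob}. The remaining assertions follow from \eqref{sob}, \eqref{gev} and Sobolev embedding.
\end{proof}

\section{Examples and concluding remarks}\label{sec5}

\begin{Ex}
For mass critical equations the theorem also gives information on solutions which are unbounded in $H^1$. Consider the cubic Schr\"odinger equation on $\R^2$, or the quintic Schr\"odinger or KdV equation on $\R$, with either sign. Let $u$ be a smooth solution and put $\Lambda=1+\sup_{[0,T]}\|\nabla u(t)\|$. The function $\Lambda^{-n/2}u(\Lambda^{-1-2\nu}t,\Lambda^{-1}x)$ solves the same equation, and it satisfies \eqref{hyp} with $\sigma=1$ and $E=\|g\|+1$. Undoing the scaling in \eqref{sob}, we get for $s>1$
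$$\|u(T)\|_{H^s}\le C_s\Lambda^s\big(\|g\|_{H^s}+\omega(\Lambda^{1+2\nu}T)^{s-1}\big).$$
Thus every smooth solution which blows up in finite time satisfies $\|u(T)\|_{H^s}\le\Lambda^{s+o(1)}$ as $T$ tends to the blow-up time. Interpolation with the mass shows that the exponent $s$ cannot be lowered.
\end{Ex}

\begin{Ex}
For $n\geq2$ one may add to \eqref{NLS} a Hartree term $(W*|u|^2)u$, with $W\in L^1(\R^n)$ real. Indeed, the local conservation of mass is unchanged. The new term is an integral, against $W$, of products of three translates of $u$ and $\bar u$, and all our norms are translation invariant.

If $n=2$, $W$ is even and there is no other nonlinear term, then \eqref{hyp} holds with $\sigma=1$ for all data. To see this, write $W$ as a bounded function plus a function which is small in $L^1$, and apply the Gagliardo--Nirenberg inequality to the energy. The polynomial bound of \cite{So2} on $\R^2$ is thus replaced by \eqref{sob}.
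\end{Ex}

\begin{Rem}
The condition $\sigma>\sigma_*$ cannot in general be relaxed to $\sigma=\sigma_*$. For the focusing cubic equation on $\R^2$ we have $\sigma_*=0$, so \eqref{hyp} would always hold, while there are smooth solutions which blow up in finite time \cite{Gl}.
\end{Rem}

\begin{Rem}
Three questions are not answered here. First, we do not claim that the rate $\omega$ is optimal, and we do not know whether the higher norms are in fact bounded. Second, a cubic term is excluded when $n=1$. Its interaction is long range, and in the focusing case the high frequency tail can carry small solitary waves, so the proof of Proposition \ref{multi} breaks down. Third, the weight \eqref{lambda} needs fast waves to escape to infinity, so the method says nothing about the periodic problem.
\end{Rem}

\appendix
\section{Proofs of the multilinear estimates}

The first lemma is a version of the transference principles in \cite{KT,HHK}. We include its short proof.

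\begin{Lemma}\label{transfer}
Let $H$ be the space of $L^2$-functions with spectrum in a given compact set. Let $(p_t)_{t\in I}$ be a measurable family of continuous seminorms on $H$ such that
$$\|p_t(S(t)\varphi)\|_{L^q(I)}\le\beta\|\varphi\|,\qquad\varphi\in H .$$
Let $z\in X$ take values in $H$.
\begin{itemize}
\item[(i)] If $2<q<\infty$, then $\|p_t(z(t))\|_{L^q(I)}\le C_q\beta\|z\|_X$.
\item[(ii)] If $q=2$ and $|I|^{1/2}p_t(\varphi)\le\Theta\beta\|\varphi\|$ for some $\Theta\geq2$ and all $t,\varphi$, then
$$\|p_t(z(t))\|_{L^2(I)}\le C\beta\log\Theta\,\|z\|_X .$$
\end{itemize}
\end{Lemma}

\begin{proof}
Let $\|z\|_X=1$ and $\zeta=S(-t)z$. Given $j\geq0$, start from $t_0$ and define
$$t_{i+1}=\inf\{t>t_i:\|\zeta(t)-\zeta(t_i)\|>2^{-j}\}$$
as long as this set is not empty. By right continuity, $\|\zeta(t_{i+1})-\zeta(t_i)\|\geq2^{-j}$. So the process stops after at most $4^j$ steps, and it produces a step function within $2^{-j}$ of $\zeta$.

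Taking differences of consecutive approximations, we write $z=\sum_jz^{(j)}$. On each of $O(4^j)$ intervals, $z^{(j)}$ is a free solution with datum in $H$ of norm $O(2^{-j})$. Therefore $\|p_t(z^{(j)}(t))\|_{L^q(I)}\le C\beta2^{-j}4^{j/q}$, which proves (i). In case (ii) the same norm is at most $C\beta\min\{1,\Theta2^{-j}\}$, and we sum over $j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lin}]
In each use of Lemma \ref{transfer}(ii) below, Bernstein's inequality allows us to take $\Theta\le N_*^C(1+|I|)$, where $N_*\geq K$ is the largest frequency involved. By \eqref{adm}, passing from a free solution to an element of $X$ then costs a factor $O((\log N_*)^2)$. In a bilinear estimate we do this once for each factor.

(a) We use the Strichartz estimates
$$\|e^{it\partial_x^2}\varphi\|_{L^6}+\big\||D|^{1/6}e^{-t\partial_x^3}\varphi\big\|_{L^6}\lesssim\|\varphi\|,\qquad\|e^{it\Delta}\varphi\|_{L^2L^{2n/(n-2)}}\lesssim\|\varphi\|\quad(n\geq3),$$
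which hold for $t\in\R$, see \cite{KeT,KPV}. For $n=2$, the kernel of $S(t)P_{\le2N}^2$ is bounded by $C\min\{N^2,|t|^{-1}\}$. The $TT^*$ argument and Young's inequality then give
$$\|S(t)P_{\le2N}\varphi\|_{L^2L^\infty}^2\lesssim\log(2+N^2|I|)\|\varphi\|^2\lesssim(\log N)^2\|\varphi\|^2 .$$
In all cases we conclude by Lemma \ref{transfer}.

(b)--(d) The map $(\xi,\eta)\mapsto(\eta-\xi,\xi^2-\eta^2)$ is injective off the diagonal, with Jacobian $2|\xi-\eta|$. So in the Schr\"odinger case Plancherel's theorem gives the identity of Ozawa and Tsutsumi \cite{OT},
\begin{equation}\label{OT}
\big\||D_r|^{1/2}(S(t)\varphi\otimes S(t)\psi)\big\|_{L^2(\R^{2n})}^2=\tfrac12\|\varphi\|^2\|\psi\|^2 .
\end{equation}
For $n\geq2$ one first takes the Fourier transform in $(y',x')$, after which the transversal evolutions are factors of modulus one. This proves (c). For (b), split the spectrum of $z$ into $2n$ sets on which $\pm\xi_j\geq N/(2\sqrt n)$. In suitable coordinates $a\otimes z$ then has $r$-frequency at least $N/(4\sqrt n)$, and we combine \eqref{OT} with \eqref{bern}.

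The map $(\xi,\eta)\mapsto(\xi+\eta,\xi^3+\eta^3)$ is at most two-to-one off a null set, with Jacobian $3|\xi^2-\eta^2|$. So in the KdV case, as in \cite{Gr}, we have for $\kappa\in\{0,1/2\}$
\begin{equation}\label{airy}
\big\||D|^\kappa(S(t)\varphi\cdot S(t)\psi)\big\|_{L^2}^2\lesssim\iint\frac{|\xi+\eta|^{2\kappa}}{|\xi^2-\eta^2|}\,|\hat\varphi(\xi)|^2|\hat\psi(\eta)|^2\,d\xi\,d\eta .
\end{equation}
In (b) we take $\kappa=0$ and use $|\xi^2-\eta^2|\gtrsim N^2$. In (d) we take $\kappa=1/2$ and use $|\xi-\eta|\geq M/2$.

(e) Let $N_*=\max N_j$. Split each $z_j$ into boundedly many pieces with spectra in intervals of length $N_*/100$. A quintuple of pieces contributes only if their spectra contain points with $\xi_1+\dots+\xi_5=0$. Three of these points have the same sign, so one of the five has modulus less than $\frac9{10}\max|\xi_j|$. Since $\max|\xi_j|\geq N_*/2$, there are two pieces on whose spectra $|\xi|-|\eta|\geq N_*/40$. By \eqref{airy}, the $L^2$-norm of their product is at most $C\ell_{N_*}N_*^{-1}\lesssim1$ times the product of their $X$-norms. We estimate the other three pieces in $L^6$ by (a).
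\end{proof}

\begin{proof}[Proof of Proposition \ref{multi}]
Estimate \eqref{alg} follows at once from \eqref{tame}, so we prove the latter. We may assume $\|a_i\|_Z=1$ for all $i$.

\smallskip
\noindent\textbf{Step 1.} We reduce to an integral estimate. Fix a partition of $I$. By duality, the corresponding $\ell^2$-sum of increments of $P_N\mathcal D(a_1,\dots,a_p)$ equals
$$\int_I\!\int\mathcal M(a_1,\dots,a_p)\,\bar z\,dx\,dt,$$
where $z=S(t)P_N\varphi_i$ on $[t_{i-1},t_i)$ and $\sum\|\varphi_i\|^2\le1$. Such a function belongs to $X_N$ and satisfies $\|z\|_X\le3$.

Since $R\geq16d$, the integral vanishes if every $a_i$ is replaced by $P_{\le N/R}a_i$. By telescoping, it is therefore a sum over $j$ and over $M>N/R$ of integrals of the same form. In each of these, the $j$-th argument is $f=P_Ma_j$, and every other argument is $b_i=a_i$ or $b_i=P_{\le N/R}a_i$. We have $\|b_i\|_Z\lesssim1$ by \eqref{conv}, and $M\geq RK$. It remains to bound each such integral by $CN^{-\gamma}\|f\|_X$.

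\smallskip
\noindent\textbf{Step 2.} Consider the Schr\"odinger case, with $p=2k+1$. By H\"older's inequality the integral is at most
$$\prod_{i\neq j}\Big(\big\||b_i|^kf\big\|_{L^2}\big\||b_i|^kz\big\|_{L^2}\Big)^{1/(2k)} .$$
So it suffices to find $\gamma>0$ such that
\begin{equation}\label{kato}
\big\||b|^kz'\big\|_{L^2}\lesssim(N')^{-\gamma}
\end{equation}
whenever $\|b\|_Z\le1$, $N'\geq RK$, $z'\in X_{N'}$ and $\|z'\|_X\le1$. We split $b=P_{\le L}b+P_{>L}b$ for a suitable $L\le N'/R$.

If $n\geq2$, choose $L$ with $L\le(N')^{1/(4nm)}<2L$. Then $L\le N'/R$ for $K_0$ large. By Bernstein's inequality and the definition of $[b]$,
$$\big\||P_{\le L}b|^kz'\big\|_{L^2}\lesssim L^{\frac{n(k-1)}2}L^{\frac{n-1}2}(N')^{-3/8}\lesssim(N')^{-1/4}.$$
Since $nk\geq2$ and $n/2-1/k\le\sigma_*$, Bernstein's inequality and Lemma \ref{lin}(a) also give
$$\big\||P_{>L}b|^kz'\big\|_{L^2}\le\|P_{>L}b\|_{L^\infty L^{nk}}^k\|z'\|_{L^2L^{2n/(n-2)}}\lesssim L^{-(\sigma-\sigma_*)}\ell_{N'} .$$
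These two bounds prove \eqref{kato}.

If $n=1$, then $k\geq2$, and we take $L=N'/R\geq K$. Since $\sigma>1/2$, both parts of $b$ are $O(1)$ in $L^\infty$. Thus
$$\big\||b|^kz'\big\|_{L^2}\lesssim\|(P_{\le L}b)z'\|_{L^2}+\|P_{>L}b\|_{L^6}^2\|z'\|_{L^6}\lesssim(N')^{-3/8}+(N')^{-2\sigma}.$$

\smallskip
\noindent\textbf{Step 3.} Consider the KdV case. We move the derivative onto $\bar z$. Since $S(t)$ commutes with complex conjugation, $z'=N^{-1}\partial_x\bar z$ belongs to $X_N$ and $\|z'\|_X\lesssim1$. So it suffices to show that
$$\Big|\int_I\!\int fz'\prod_{i\neq j}b_i\,dx\,dt\Big|\lesssim N^{-3/2}\qquad\text{if }\|f\|_X\le1 .$$
Let $L=N/R^2\geq K$. Split each $b_i$ into a low part $P_{\le L}b_i$ and a high part $P_{>L}b_i$. Both are $O(1)$ in $L^\infty$. By the definition of $[b_i]$, the product of a low part with $f$ or with $z'$ is $O(N^{-7/8})$ in $L^2$. By Lemma \ref{lin}(a), a high part is $O(N^{-1/2})$ in $L^6$. There are four cases, and in each of them the factors not mentioned are estimated in $L^\infty$.
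\begin{itemize}
\item If at least two factors are low, we pair one with $f$ and one with $z'$. This gives $O(N^{-7/4})$.
\item If exactly one factor is low, we pair it with $z'$. Since $p\geq4$, at least two factors are high. We estimate these two and $f$ in $L^6$, and get $O(N^{-15/8})$.
\item If no factor is low and $p\geq5$, we estimate $f$, $z'$ and four high factors in $L^6$. This gives $O(N^{-2})$.
\item If no factor is low and $p=4$, we decompose the three high factors dyadically and use Lemma \ref{lin}(e). This gives $O(L^{-3\sigma})=O(N^{-3/2})$.
\end{itemize}
Hence \eqref{tame} holds with $\gamma=1/2$ in the KdV case.
\end{proof}

\end{document}
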